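\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newcommand{\GG}{{^{G}_{G}\mathcal{YD}^{\Phi}}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Gal}{\operatorname{Gal}(\overline{\QQ}/\QQ)}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
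\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}

\title{\textbf{A Galois Obstruction for Nichols Algebras over Coquasi-Hopf Algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a necessary condition for a Nichols algebra in a braided fusion category to be finite: certain parts of the first cohomology of curves, determined by the braiding on three strands, must be purely holomorphic or purely antiholomorphic. The proof compares duality with the action of $\Gal$ on braided categories. We deduce that any two elements of the support generate a solvable group. This holds in $\GG$ for every finite group $G$ and every $3$-cocycle $\Phi$, and more generally in every braided fusion category containing $\Rep G$. As an application we show that, for any $\Phi$, the transpositions of $S_5$ are the only class of involutions that generates a non-solvable group and can support a finite-dimensional Nichols algebra.
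\end{abstract}

\section{Introduction}

To classify finite-dimensional pointed Hopf algebras and coquasi-Hopf algebras, one must decide which Nichols algebras are finite-dimensional. For direct sums of several simple objects the main tool is the Weyl groupoid. It gave the classification in diagonal type \cite{Hec} and over non-abelian groups \cite{HV}. Li and Liu \cite{LL} extended it to the category $\GG$ of Yetter--Drinfeld modules twisted by a $3$-cocycle $\Phi$, aiming at a non-abelian counterpart of the classification over abelian groups \cite{HLYY}. Li \cite{Li} then settled the case of two simple summands.

The Weyl groupoid of a single simple object carries no information. For $\Phi=1$ and solvable groups this case was solved by reduction to positive characteristic \cite{AHV}; for transpositions, see the recent work \cite{FK} on Fomin--Kirillov algebras. For non-solvable groups the usual method is to find a subrack that is already known to give an infinite-dimensional Nichols algebra. It fails when all proper subracks are abelian, and it is tied to groups.

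This paper gives an obstruction that needs no subrack and applies in every braided fusion category. It is expressed by the following data.

\begin{definition}\label{def:main}
Let $\cC$ be a braided fusion category over $\CC$ and $V,\lambda,\mu\in\cC$. Fix a decomposition of $V$ into simple objects, and let $t$ act on each summand by a root of unity. On $M_t(\lambda,\mu)=\Hom(\mu,V\otimes V\otimes\lambda)$ consider the operators
\[
s=-c_{V,V}\otimes\id_\lambda,\qquad J=\id_V\otimes\bigl(c_{\lambda,V}\,c_{V,\lambda}\,(t\otimes\id_\lambda)\bigr).
\]
The operator $(sJ)^2$ commutes with both. Let $\Gamma=\langle s,J\mid (sJ)^2=1\rangle$. If $T$ has eigenvalues $e^{2\pi i\beta_j}$ with $0\le\beta_j<1$, put $e(T)=\sum_j\beta_j$. For a representation $W$ of $\Gamma$ with finite image, put
\[
p(W)=e(s)+e(J)+e(sJ)-\dim W+\dim W^\Gamma .
\]
\end{definition}

The integers $p(W)$ and $p(W^*)$ are the Hodge numbers of a curve with coefficients in $W$. We call $\bB(V)$ \emph{finite} if it vanishes in large degrees.

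\begin{theorema}[Theorem \ref{thm:A}]
Suppose that $\bB(V)$ is finite and that $s,J$ generate a finite group of operators on $M_t(\lambda,\mu)$. Let $W$ be an irreducible subrepresentation on which $(sJ)^2=1$. Then $p(W)=0$ or $p(W^*)=0$. If $J$ fixes a nonzero vector of $W$, then both vanish.
\end{theorema}

If $\cC$ contains $\Rep G$ as a Tannakian subcategory, every object has a support in $G$. The basic example is $\GG$. Another is the center of any $G$-graded fusion category, which includes Yetter--Drinfeld modules over semisimple Hopf and coquasi-Hopf algebras. The next result has no exceptions and no hypothesis on the associator.

\begin{theoremb}[Theorem \ref{thm:B}, Corollary \ref{cor:B}]
Let $\cC$ be a braided fusion category containing $\Rep G$, and let $V\in\cC$ have a finite Nichols algebra. Then any two elements of $\supp V$ generate a solvable subgroup of $G$. Consequently $x^3$ is a $2$-element modulo the solvable radical of $G$, for every $x\in\supp V$.
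\end{theoremb}

Two involutions always generate a solvable group, so Theorem B says nothing about them. In $\GG$ they are handled by a refinement of Theorem A.

\begin{theoremc}[Theorem \ref{thm:C}]
Let $G$ be a non-solvable finite group generated by a conjugacy class $X$ of involutions, and let $\Phi$ be any $3$-cocycle. If a simple object of $\GG$ with support $X$ has a finite-dimensional Nichols algebra, then $G\cong S_5$ and $X$ is the class of transpositions.
\end{theoremc}

The exception does occur for $\Phi=1$; see \cite{GHV}. Theorems B and C imply that every finite-dimensional pointed coquasi-Hopf algebra with group $S_n$, $n\ge6$, is cosemisimple. They fall short of a full classification in $\GG$. We do not treat the classes of non-involutions in which all pairs generate solvable groups. By Corollary \ref{cor:B}, these are classes of $2$-elements and a short list of classes of order $3$ in each almost simple quotient.

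Braid group orbits were used to study Nichols algebras in \cite{GHV,HLV}, under extra hypotheses on the number of relations. The link with the cohomology of Hurwitz spaces is developed in \cite{ETW,KS,Ma}, and Hodge structures on conformal blocks of semisimple categories are constructed in \cite{God}. The twisting of braided categories used here is due to Drinfeld \cite{Dr}. Our contribution is to compare this twisting with duality in the Yetter--Drinfeld category of $\bB(V)$, where the existence of duals is what uses finiteness.

Section 2 collects the background. Section 3 constructs a braided equivalence between two Galois twists and derives Theorem A. Section 4 proves Theorem B. Section 5 contains the applications to $\GG$.

\section{Preliminaries}

Associators are suppressed except when we twist them. We write $|g|$ for the order of a group element.

\subsection{Nichols algebras and supports}\label{sec:supp}

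The degree $n$ part of $\bB(V)$ is the image of the quantum symmetrizer on $V^{\otimes n}$; see \cite{HS}. In a braided fusion category, $c_{V,V}$ has finite order \cite{Et}.

Suppose $\Rep G\subset\cC$ is Tannakian. Then $\cC$ is the equivariantization of a braided $G$-crossed category $\cC_G=\bigoplus_g\cC_g$ \cite[\S4]{DGNO}. Write $V=\bigoplus_gV_g$ in $\cC_G$ and $\supp V=\{g:V_g\neq0\}$. This set is stable under conjugation. The braiding maps $V_g\otimes V_h$ to $V_{ghg^{-1}}\otimes V_g$, and the double braiding of $V_h$ with $\rho\in\Rep G$ is $\rho(h)$.

For $K\le G$, the equivariantization $(\bigoplus_{g\in K}\cC_g)^K$ is a braided fusion category containing $\Rep K$. The quantum symmetrizers of $V$ restrict to those of $\bigoplus_{g\in K}V_g$. So if $\bB(V)$ is finite, every subobject of $\bigoplus_{g\in K}V_g$ has a finite Nichols algebra. We use this restriction to subgroups freely.

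\subsection{Yetter--Drinfeld modules over a Nichols algebra}\label{sec:YD}

Let $B=\bB(V)$ be finite. The $\ZZ$-graded left Yetter--Drinfeld modules over $B$ in $\cC$ form a rigid braided category \cite{Bes}, with braiding
\[
\bc_{X,Y}=(\mathrm{act}_Y\otimes\id)(\id\otimes c_{X,Y})(\delta_X\otimes\id).
\]
On lowest components the coaction is trivial, so there $\bc$ agrees with $c$. We identify $B_2$ with $\im(1+c)\subset V\otimes V$ through $\Delta_{1,1}$. Two standard modules are needed.

The module $E$ is $B$ with the regular action and the coadjoint coaction. It has the submodule $B^+=\bigoplus_{n>0}B_n$, with quotient $\one$. In low degrees
\begin{equation}\label{eq:coad}
\delta(1)=1\otimes1,\qquad \delta(v)=1\otimes v\ \ (v\in V),\qquad \delta(b)=1\otimes b+(1-c)b\ \ (b\in B_2),
\end{equation}
where $(1-c)b\in B_1\otimes E_1$.

The coinduced module $N(\lambda)$ is $B\otimes\lambda$ with coaction $\Delta\otimes\id$. If $X$ has lowest component $X_d$, then the coaction followed by projection to $X_d$ is a morphism $X\to N(X_d)$, up to a shift of degrees. It is the identity on $X_d$.

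\subsection{Hodge numbers}\label{sec:hodge}

The subgroup $\Pi=\langle s^2,J\rangle$ has index $2$ in $\Gamma$ and is free. We identify it with the fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ at the tangential base point $\vec{01}$.

Let $W$ be a representation of $\Gamma$ with finite image. Choose a characteristic subgroup of finite index in $\Pi$ that acts trivially on $W$. Let $C$ be the corresponding compact curve and $Q$ the quotient of $\Gamma$ by this subgroup. Put
\[
P(W)=\ker\bigl(H^1(\Gamma,W)\to H^1(\langle s\rangle,W)\bigr),\qquad
H(W)=\ker\bigl(P(W)\to H^1(\langle J\rangle,W)\bigr).
\]
Then $H(W)=(H^1(C,\CC)\otimes W)^Q$. If $W^\Gamma=0$, then $P(W)/H(W)\cong H^1(\langle J\rangle,W)$. By the Chevalley--Weil formula \cite{CW}, the two Hodge numbers of $H(W)$ are $p(W)$ and $p(W^*)$, in an order independent of $W$. In particular they are nonnegative, and
\begin{equation}\label{eq:dim}
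p(W)+p(W^*)=\dim W-\dim W^s-\dim W^J-\dim W^{sJ}+2\dim W^\Gamma .
\end{equation}

\subsection{Galois twists of braided categories}\label{sec:GT}

We recall the following from \cite{Dr,Ih}. Each $\sigma\in\Gal$ determines $\chi=\chi(\sigma)\in\widehat\ZZ^\times$ and an element $f=f_\sigma(a,b)$ of the closed commutator subgroup of the free profinite group on $a,b$. It satisfies $f(a,b)f(b,a)=1$. The element $\sigma$ acts on the profinite braid group on three strands by
\[
\sigma_1\mapsto\sigma_1^\chi,\qquad \sigma_2\mapsto f^{-1}\sigma_2^\chi f,\qquad f=f(\sigma_1^2,\sigma_2^2).
\]
With $s=\sigma_1$ and $J=\sigma_2^2$, the element $(sJ)^2$ is the full twist, and we obtain an action on $\widehat\Gamma$. On $\widehat\Pi$ it is the usual Galois action. Complex conjugation $\kappa$ has $(\chi,f)=(-1,1)$. Hence $\sigma'=\kappa\sigma\kappa$ corresponds to $(\chi,f(a^{-1},b^{-1}))$.

Let $\cY$ be a braided category whose automorphism groups are profinite, compatibly with the tensor product. Multiply its associator by $f(\bc_{12}^2,\bc_{23}^2)$ and replace its braiding by $\bc(\bc^2)^{(\chi-1)/2}$. The result is a braided category $\cY^\sigma$, and the construction respects continuous braided functors. A braid $\beta$ acts on $(X\otimes Y)\otimes Z$ in $\cY^\sigma$ as $\sigma(\beta)$ acts in $\cY$.

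If $\sigma$ acts trivially on $Q$, we write $\sigma^*$ for the operator $z\mapsto z\circ\sigma$ on $H^1(\Gamma,W)$ and $H^1(\Pi,W)$, with $\ell$-adic coefficients. On $H(W)$ it is the inverse of the Galois action on the \'etale cohomology of $C$.

\section{Monoidal equivalence between Galois twists}

Throughout this section $B=\bB(V)$ is finite. The category $\cC$ is defined over a number field \cite{ENO}, and so is $B$. Choose a prime $\ell$ at which all their structure constants are integral, including those of the dualities and of the antipode and its inverse. Fix $\Ql\cong\CC$, and let $\mathcal O$ be an $\ell$-adic ring of integers containing these constants.

Let $\cY$ be the category of graded Yetter--Drinfeld modules over $B$ whose multiplicity spaces are free $\mathcal O$-modules of finite rank. It is rigid and braided, its automorphism groups are profinite, and it contains $E$, $B^+$ and all $N(\lambda)$. The letter $U$ denotes an open normal subgroup of $\Gal$, which we shrink when necessary.

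\subsection{The equivalence}

\begin{prop}\label{prop:F}
For $\sigma\in U$ there are natural automorphisms $F_{X,Y}$ of $X\otimes Y$ making the identity functor a braided equivalence between $\cY^\sigma$ and $\cY^{\sigma'}$. They are unaffected by shifts of degree, and $F_{\one,Y}=F_{X,\one}=\id$. Moreover $F_{I,Y}=\id$ whenever $I$ is invertible with trivial action and coaction.
\end{prop}

\begin{proof}
Modulo the maximal ideal of $\mathcal O$, and forgetting the grading, the objects of $\cY$ lie in a finite abelian category over a finite field. There the triple tensor product has finitely many natural automorphisms. So we can choose $U$ such that the associators of $\cY$ and $\cY^\sigma$ agree modulo the maximal ideal.

The zigzag composites formed in $\cY^\sigma$ from the old evaluations and coevaluations are then congruent to identities, hence invertible. After correcting the coevaluations, we see that $\cY^\sigma$ is rigid, with the same duality functor $D$ and the same evaluations as $\cY$.

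For a braided category $\mathcal Z$, let $\mathcal Z^\flat$ be obtained by reversing both the arrows and the order of the tensor product. If $\mathcal Z$ is rigid, its duality functor is canonically a braided equivalence $\mathcal Z^\flat\to\mathcal Z$. We thus have two braided equivalences
\[
(D,\gamma):(\cY^\flat)^\sigma\to\cY^\sigma,\qquad (D,\gamma^\sigma):(\cY^\sigma)^\flat\to\cY^\sigma .
\]
The first is the twist of the duality of $\cY$, and the second is the duality of $\cY^\sigma$.

Passing to $\cY^\flat$ interchanges $a=\bc_{12}^2$ with $b=\bc_{23}^2$ and reverses words. It therefore turns $f(a,b)$ into $f(b^{-1},a^{-1})^{-1}=f(a^{-1},b^{-1})$. Hence $(\cY^\flat)^\sigma=(\cY^{\sigma'})^\flat$. Comparing the two equivalences gives $F$. Nothing in the construction depends on shifts of degree.

Finally, $\gamma^\sigma_{I,Y}$ is defined from evaluations and from associators having $I^*$ as one entry. Double braidings with $I^*$ commute with all morphisms, and $f$ lies in the commutator subgroup. So these associators are unchanged by the twist, and $F_{I,Y}=\id$. The same argument gives $F_{X,\one}=\id$.
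\end{proof}

Put $F^{(3)}=F_{X\otimes Y,Z}(F_{X,Y}\otimes\id)$, replacing $F$ by its inverse if necessary. Then
\begin{equation}\label{eq:int}
F^{(3)}\sigma(\beta)=\sigma'(\beta)F^{(3)}
\end{equation}
for every braid $\beta$ that preserves the labels $X,Y,Z$. Also $F_{X,Y}$ commutes with $(\bc^2)^{\chi}$, and hence with $\bc^2$.

\subsection{The action on cohomology}

Take $t=\id$, and suppose that $s,J$ generate a finite group on $M=\Hom(\mu,V\otimes V\otimes\lambda)$. Let $M_0$ be the part fixed by $(sJ)^2$. The object $V\otimes V\otimes\lambda$ is the lowest component of $B^+\otimes B^+\otimes N(\lambda)$, so $F^{(3)}$ induces an operator $F_0$ on $M$. Shrink $U$ so that $\sigma(\beta)$ and $\beta$ act alike on $M$. By \eqref{eq:int}, $F_0$ then commutes with $s$ and $J$.

\begin{prop}\label{prop:key}
For $\sigma\in U$ we have $\sigma'^*=F_0\,\sigma^*$ on $P(M_0)$.
\end{prop}

\begin{proof}
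Put $X=B^+$ and $Y=N(\lambda)$. We apply $\Hom(\mu,-)$ throughout without writing it. In total degree $2$ there is an exact sequence of representations of $\Pi=\langle\bc^2_{X,E},\bc^2_{E,Y}\rangle$,
\[
0\to M\to (X\otimes E\otimes Y)_2\to (X\otimes Y)_2\to0,
\]
with trivial action on the quotient. Let $\partial:(X\otimes Y)_2\to H^1(\Pi,M_0)$ be the connecting map followed by the projection to $M_0$.

By naturality, $F^{(3)}$ acts as $F_0$ on the subspace and as $F_{X,Y}$ on the quotient. So \eqref{eq:int} gives
\begin{equation}\label{eq:conn}
F_0\,\sigma^*\partial(w)=\sigma'^*\partial(F_{X,Y}w).
\end{equation}
The full twist commutes with $\Pi$. It acts as $\bc^2_{X,Y}$ on the quotient and trivially on $M_0$. Hence $\partial$ vanishes on the image of $\bc^2_{X,Y}-1$.

Let $m\in Y_2=\im(1+c)\subset M$ lie in $M_0$, and put $w=(\bc^2_{E,Y}-1)(1\otimes m)$. Since $F_{\one,Y}=\id$, we have $F_{E,Y}(1\otimes m)=1\otimes m+w'$ with $w'\in(X\otimes Y)_2$. Therefore $F_{X,Y}w=w+(\bc^2_{X,Y}-1)w'$. Now \eqref{eq:conn} shows that $\sigma'^*=F_0\sigma^*$ on $\partial(w)$.

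It remains to compute $\partial(w)$. For $u\in Y$ we have $\bc^2_{E,Y}(1\otimes u)=\delta(u)$. So $w$ is the sum of two copies of $m$, one in $B_1\otimes Y_1$ and one in $B_2\otimes Y_0$. Lift $w$ by inserting $1\in E$ in the middle, and let $z$ be the resulting cocycle. Only the first copy contributes to $z(J)$. By \eqref{eq:coad}, only the second contributes to $z(s^2)$. We find
\[
z(J)=m,\qquad z(s^2)=c(1-c)m .
\]
Recall that $s=-c$. Thus $z$ is the restriction of the cocycle $\tilde z$ on $\Gamma=\langle sJ\rangle*\langle s\rangle$ given by $\tilde z(sJ)=0$ and $\tilde z(s)=cm$.

Every class in $H^1(\Gamma,M_0)$ has a representative vanishing on the involution $sJ$. It lies in $P(M_0)$ exactly when its value on $s$ lies in $(1-s)M_0$. So the classes of the $\tilde z$ exhaust $P(M_0)$. Restriction from $\Gamma$ to $\Pi$ is injective, which completes the proof.
\end{proof}

\subsection{From the Galois action to Hodge types}

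\begin{lemma}\label{lem:hodge}
Let $W$ be a representation of $\Gamma$ with finite image. Suppose that $\sigma'^*=\psi(\sigma)\sigma^*$ on $H(W)$ for all $\sigma\in U$, with scalars $\psi(\sigma)$. Then $p(W)p(W^*)=0$. If $\psi=1$, then $H(W)=0$.
\end{lemma}

\begin{proof}
We may assume $H(W)\ne0$, so that $\psi$ is a continuous character. Let $k$ be a non-real cyclotomic splitting field of $Q$. Let $H\subset H^1(C,k)$ be the sum of the isotypic components that contribute to $H(W)$, and let $H'=\kappa H$. Both are first cohomology groups of abelian varieties with an action of $k$.

The map $\kappa:H\to H'$ is $k$-linear and interchanges the Hodge types $(1,0)$ and $(0,1)$. By hypothesis it is a $U$-equivariant isomorphism $(H\otimes_k\Ql)\otimes\psi^{-1}\to H'\otimes_k\Ql$.

For an embedding $\tau:k\to\CC$, let $(a_\tau,b_\tau)$ be the Hodge numbers of $H\otimes_\tau\CC$. Those of $H'\otimes_\tau\CC$ are $(b_\tau,a_\tau)$. By the Hodge--Tate decomposition, a character twist carries one multiset of weights to the other by a translation. So $n_\tau=(b_\tau-a_\tau)/(a_\tau+b_\tau)$ is an integer. Let $T$ be the $k$-Hodge structure of rank one with types $(n_\tau,-n_\tau)$. It is of CM type, so it is obtained by tensor constructions from CM abelian varieties.

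By Deligne's theorem \cite{Del}, a morphism of Hodge structures between such constructions on abelian varieties is equivariant for an open subgroup of the Galois group. We use this twice. First, $T^{\otimes\dim H}\cong\det H'\otimes(\det H)^{-1}$. So the $\ell$-adic character of $T$ is $\psi^{-1}$ on an open subgroup. Second, $H\otimes_kT$ is polarizable and has the Hodge numbers of $H'$. So it is the first cohomology of an abelian variety, compatibly with the Galois actions.

Now $\kappa$ is a rational map $H\otimes_kT\to H'$ whose $\ell$-adic realization is equivariant for an open subgroup. By Faltings' isogeny theorem \cite{Fal}, it is a morphism of Hodge structures. At the given embedding it therefore sends type $(i,j)$ in $H$ to type $(i+n_\tau,j-n_\tau)$. It also sends it to type $(j,i)$. Hence only one type occurs in $H\otimes_\tau\CC$, and $n_\tau\ne0$. The latter shows that $\psi\neq1$.
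\end{proof}

\subsection{Main theorem}

\begin{thm}\label{thm:A}
Suppose that $\bB(V)$ is finite and that $s,J$ generate a finite group on $M_t(\lambda,\mu)$. Let $W$ be an irreducible subrepresentation on which $(sJ)^2=1$.
\begin{enumerate}
\item[\rm(1)] We have $p(W)p(W^*)=0$.
\item[\rm(2)] If $W^J\neq0$, then $p(W)=p(W^*)=0$.
\end{enumerate}
Suppose in addition that $V$ is simple and that all braid group representations of $\cC$ have finite image.
\begin{enumerate}
\item[\rm(3)] Let $\lambda,\mu$ be simple and let $(sJ)^2=1$ on $M_t(\lambda,\mu)$. Then {\rm(1)} holds for $M_t(\lambda,\mu)$ in place of $W$. It also holds for the direct sum of all those $M_t(\lambda,\lambda)$, with $\lambda$ simple, on which $(sJ)^2=1$.
\end{enumerate}
\end{thm}

\begin{proof}
We first reduce to $t=\id$. Let $V=\bigoplus_{i=1}^rV_i$, and let $A=(\ZZ/n)^r$ with $t^n=\id$. Replace $\cC$ by $\cC\boxtimes{}^A_A\mathcal{YD}$. Place $V_i$ in degree the $i$-th generator of $A$, with trivial action, and let $A$ act on $\lambda$ by the character $t$. The braiding of $V$ does not change, and $t$ is absorbed in the double braiding with $\lambda$.

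(1) On the isotypic component $W\otimes\CC^d$ of $M_0$, the operator $F_0$ acts on the second factor. On $P(W)\otimes\CC^d$, the operators $\sigma^*$ and $\sigma'^*$ act on the first. So if $P(W)\neq0$, Proposition \ref{prop:key} forces $F_0$ to be a scalar $\psi_W(\sigma)$ on this component, and $\sigma'^*=\psi_W(\sigma)\sigma^*$ on $P(W)$. Apply Lemma \ref{lem:hodge}.

(2) We may assume that $W$ is nontrivial. Then $P(W)/H(W)\cong H^1(\langle J\rangle,W)$ is nonzero. Shrink $U$ so that all $f_\sigma$ act trivially on $W$. Then $\sigma^*$ and $\sigma'^*$ both act on this quotient by $\chi(\sigma)$. So $\psi_W=1$, and Lemma \ref{lem:hodge} applies.

(3) Shrink $U$ so that $\cC^\sigma=\cC$. Let $F^0_{\lambda,\nu}$ be the restriction of $F_{N(\lambda),N(\nu)}$ to degree $0$. By the morphisms $X\to N(X_d)$, the family $F^0$ describes $F$ on all lowest components. So it is a tensor structure on the identity functor of $\cC$.

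A fusion category has finitely many tensor autoequivalences \cite{ENO}. Hence there is a fixed $q$ such that $(F^0)^q$ is the coboundary of a natural automorphism $u$ of the identity functor. For every constituent $W$ of $\Hom(\mu,V\otimes V\otimes\lambda)$ with $P(W)\ne0$, we obtain
\[
\psi_W(\sigma)^q=u_\mu\,u_V^{-2}\,u_\lambda^{-1}.
\]
So all these $\psi_W$ agree on an open subgroup, and Lemma \ref{lem:hodge} applies to the whole representation.

For the last claim, only two values of $t$ occur, and we choose one group $A$ for both. After the reduction we have $\mu=I\otimes\lambda$, where $I$ is the line of degree $2\in A$ with trivial action. This $I$ centralizes $V$, so Proposition \ref{prop:F} gives $u_\mu=u_Iu_\lambda$. Thus $\psi_W(\sigma)^q=u_Iu_V^{-2}$ is independent of $\lambda$ and $t$.
\end{proof}

\section{Pairs of elements in the support}

In this section $\Rep G\subset\cC$ and $\bB(V)$ is finite. Fix $x,y\in\supp V$. By Section \ref{sec:supp} we may replace $G$ by $K=\langle x,y\rangle$.

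\subsection{The representations attached to a pair}

Let $\rho$ be an irreducible representation of $K$ of degree $n>1$ whose image has trivial center. In formulas we write $x,y$ for $\rho(x),\rho(y)$. Put $b=xy$ and $m=|b|$, so that $m\ge2$.

Let $L$ be the length of the orbit of $(x,y)$ in $\rho(K)^2$ under $(g,h)\mapsto(ghg^{-1},g)$. On this orbit the square of the map is conjugation by $b$. So $L\ge3$, and $L=m$ if $L$ is odd, while $L=2m$ if $L$ is even.

Take $\lambda=\rho$, and let $\mu$ be the image of $V\otimes V$ under the left adjoint of $\cC\to\cC_K$. Then
\[
M:=M_t(\lambda,\mu)=\End_{\cC_K}(V\otimes V)\otimes\CC^n .
\]
The first factor is graded by the degrees $(g,h)$ of the target. The operator $s$ acts on the first factor, and $J$ acts in degree $(g,h)$ by $t\rho(h)$. Since $s$ has finite order and permutes the degrees, $s$ and $J$ generate a finite group.

If $x,y$ are not conjugate in $K$, let $t$ act by $t_1$ in degrees conjugate to $x$ and by $t_2$ elsewhere. If they are conjugate, let $t=t_1=t_2$ be a scalar.

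\begin{lemma}\label{lem:reps}
There is a root of unity $\omega$ with the following property.
\begin{enumerate}
\item[\rm(1)] Suppose that $x,y$ are not conjugate in $K$, or that $L$ is even. Whenever $(t_1t_2)^m\omega=1$, the space $M$ contains the representation $W_{t_1,t_2}$ of $\Gamma$ induced from
\[
\Pi\to GL_n,\qquad J\mapsto t_2y,\quad s^2\mapsto(t_1t_2b)^{-1}.
\]
\item[\rm(2)] Suppose that $x,y$ are conjugate in $K$ and $L$ is odd, and put $d=b^{(L+1)/2}$. Whenever $\zeta^L=\omega$ and $t=\pm\zeta^{-1}$, the space $M$ contains the irreducible representation $s\mapsto\zeta d^{-1}$, $J\mapsto ty$ of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the sum of the components of $\End_{\cC_K}(V\otimes V)$ whose degrees lie in $x^K\times y^K$ and have image $(x,y)$ under $\rho$. It is stable under $s^{2m}$ in case (1) and under $s^L$ in case (2). Let $u$ be an eigenvector of this operator, with eigenvalue $\omega$. For $v\in\CC^n$ put
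\[
\phi(v)=\sum_{i=0}^{m-1}(t_1t_2)^is^{2i}u\otimes b^iv\quad\text{in case (1)},\qquad
\phi(v)=\sum_{i=0}^{L-1}\zeta^{-i}s^iu\otimes d^iv\quad\text{in case (2)}.
\]
The degree of $s^{2i}u$ is the conjugate of $(x,y)$ by $b^i$. In case (2) the degree of $s^iu$ is its conjugate by $d^i$. So $\phi$ intertwines the stated operators. The element $(sJ)^2$ acts as $t_1t_2\,s^2\otimes b$, hence trivially on the image of $\phi$. In case (1), the images of $\phi$ and $s\phi$ lie in different degrees and span the induced representation.
\end{proof}

In case (1), $sJs^{-1}$ acts on the inducing representation by a conjugate of $t_1x$. Hence, for $W=W_{t_1,t_2}$,
\begin{equation}\label{eq:ind}
\begin{aligned}
p(W)&=e(t_1x)+e(t_2y)+e((t_1t_2b)^{-1})-n,\\
p(W)+p(W^*)&=n-\dim\ker(t_1x-1)-\dim\ker(t_2y-1)-\dim\ker(t_1t_2b-1).
\end{aligned}
\end{equation}

\subsection{Rational characters of odd degree}

\begin{prop}\label{prop:braid}
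Suppose that $n$ is odd and that the character of $\rho$ is rational. Then $x,y$ are conjugate in $K$, and $L=3$.
\end{prop}

\begin{proof}
\textbf{Step 1. The elements are conjugate.} Suppose not. Fix $\pi$ with $\pi^m\omega=1$ and put $h=n-\dim\ker(\pi b-1)$. Let $f(\tau)=p(W_{t_1,t_2})$, where $t_2=e^{2\pi i\tau}$ and $t_1t_2=\pi$. By \eqref{eq:ind}, $f$ is a step function. For all but finitely many rational $\tau$ modulo $\ZZ$, the operators $t_1x$ and $t_2y$ have different spectra, so $W_{t_1,t_2}$ is irreducible. By Theorem \ref{thm:A}(1), $f$ takes only the values $0$ and $h$ away from its jumps.

Choose $\tau$ such that $n_y=\dim\ker(t_2y-1)>0$, and put $n_x=\dim\ker(t_1x-1)$. The two Hodge numbers at $\tau$ are $f(\tau^-)-n_y$ and $h-f(\tau^-)-n_x$. They are nonnegative, so $f(\tau^-)=h$ and $n_x=0$. Then $f(\tau^+)=h-n_y$ must be $0$.

Thus every eigenvalue of $y$ has multiplicity $h$. As $y$ is not scalar and $n$ is odd, $h\le n/3$. So $\pi^{-1}$ is an eigenvalue of $b$ of multiplicity at least $2n/3$. This holds for $m\ge2$ values of $\pi$, which is absurd.

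\textbf{Step 2. If $\omega\ne1$, then $L=3$.} Let $W$ be an irreducible constituent of a representation in Lemma \ref{lem:reps}. Its dimension $n'$ is $n$ or $2n$, and $s^L=\omega$ on $W$. Let $W(\tau)$ be the twist of $W$ in which $s$ is multiplied by $e^{2\pi i\tau}$ and $J$ by $e^{-2\pi i\tau}$. For $\tau\in\frac1L\ZZ$, the representation $W(\tau)$ again occurs in Lemma \ref{lem:reps}, and so does the one obtained by changing the sign of $J$. We choose this sign so that the $(-1)$-eigenspace of $sJ$ has dimension $h\ge n'/2$.

Every eigenspace of $s$ or $J$ has dimension less than $h$. Indeed, by irreducibility it meets the $(-1)$-eigenspace of $sJ$ trivially. So its dimension is at most $n'-h\le h$, and equality forces $n'=2n$ and $h=n$. In that case the multiplicities for $J$ are even, and those for $s$ are multiplicities of the non-scalar matrix $b$. Neither can equal $n$.

Let $\tau\in\frac1L\ZZ$. Then $s$ has no fixed vector on $W(\tau)$, so the sum of the Hodge numbers is $h-\dim W(\tau)^J>0$. By Theorem \ref{thm:A}(2) we get $W(\tau)^J=0$. By Theorem \ref{thm:A}(1), $f(\tau):=p(W(\tau))$ is $0$ or $h$.

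As a function on $\mathbb R/\ZZ$, $f$ is a step function with mean $h/2$. It jumps up at the eigenvalues of $J$ and down at those of $s$. In the $j$-th interval between consecutive points of $\frac1L\ZZ$, there is a single downward contribution, of size $d_j<h$, and $\sum d_j=n'$. So $f$ cannot pass from $h$ to $0$ in one interval, and it is constant on $\frac1L\ZZ$.

If this constant is $0$, then $f\le d_j$ on the $j$-th interval, and $f=0$ near its ends. If it is $h$, the same holds for $h-f$. In both cases $h/2<n'/L$, so $L<4$.

\textbf{Step 3. If $\omega=1$, then $L$ is odd.} Suppose $L$ is even and take $t=\pm1$. Then $W_{t,t}$ is self-dual. If it is reducible, its two constituents have dimension $n$ and differ by the sign of $s$. Were they dual to each other, we would have $\det(s)^2=-1$ on each, as $n$ is odd. But $\det(s^2)=\det(x)^{-2}=1$. So every constituent is self-dual, and its Hodge numbers vanish by Theorem \ref{thm:A}(1).

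By \eqref{eq:ind}, the eigenvalues $1$ and $-1$ of $x$ have the same multiplicity. This is impossible for a real matrix of odd size.

\textbf{Step 4. If $\omega=1$ and $L$ is odd, then $L=3$.} Suppose $L=2k+1$ with $k\ge2$. Let $m_j$ be the multiplicity of $e^{2\pi ij/L}$ for $d$. For a set $I$, let $\nu I$ be the number of eigenvalues $e^{2\pi i\beta}$ of $y$ with $\beta\in I$. Let $W^\pm(\tau)$ be the representation $s\mapsto e^{2\pi i\tau}d^{-1}$, $J\mapsto\pm e^{-2\pi i\tau}y$. Its dual is $W^\pm(-\tau)$.

By Theorem \ref{thm:A}(1), the Hodge numbers of $W^\pm(0)$ vanish. Adding \eqref{eq:dim} for the two signs gives $n=2m_0+\nu\{0\}+\nu\{\frac12\}$, that is, $m_0=\nu(0,\frac12)$. Counting jumps from $\tau=0$, we get
\begin{align*}
p(W^+(k/L))&=\nu[0,k/L)-(m_1+\dots+m_k),\\
p(W^+(-k/L))&=m_0+\dots+m_{k-1}-\nu(0,k/L]\ \ge\ m_1+\dots+m_{k-1}.
\end{align*}
By rationality $m_k=m_1$, and $d\neq1$. So the second number is positive and the first is zero. The same argument applies to $W^-$, with $-y$ in place of $y$. Hence
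\begin{equation}\label{eq:two}
\nu\bigl[0,\tfrac12-\tfrac1{2L}\bigr)=\tfrac12(n-m_0)=\nu\bigl(\tfrac1{2L},\tfrac12\bigr].
\end{equation}
Since $n-m_0=\nu[0,\frac12]$, adding the two equalities gives $\nu(\frac1{2L},\frac12-\frac1{2L})=0$.

Let $\xi$ be a non-real eigenvalue of $y$. By rationality, all Galois conjugates of $\xi^2$ have positive real part. A root of unity with this property has order $1$ or $6$, so $\xi$ has order $12$. As $\nu\{\frac1{12}\}=\nu\{\frac5{12}\}$, equation \eqref{eq:two} reduces to $\nu\{0\}=\nu\{\frac12\}$. Then $n$ is even, a contradiction.
\end{proof}

We use the following theorem of Navarro and Tiep \cite{NT1,NT2}, see also \cite{Hung}: \emph{if every nonlinear rational irreducible character of a finite group has even degree, then the group has a normal $2$-complement.} The extension argument in the next proof is also theirs.

\begin{lemma}\label{lem:NT}
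A non-solvable finite group $K$ has an irreducible representation of odd degree, with rational character, whose image is non-solvable and has trivial center.
\end{lemma}

\begin{proof}
Let $N$ be the last term of the derived series of $K$, and let $P$ be a Sylow $2$-subgroup of $K$. By the odd order theorem, $NP$ has no normal $2$-complement. So it has a nonlinear rational irreducible character of odd degree. The restriction $\theta$ of this character to $N$ is irreducible, and its inertia group $I$ has odd index in $K$.

Realize $\theta$ in $SO(\theta(1))$. As the degree is odd, each element of $I$ acts on $\theta(N)$ as conjugation by a unique element of $SO(\theta(1))$. This gives the unique real extension of $\theta$ to $I$ with trivial determinant. By uniqueness its character is rational.

Inducing to $K$ gives an irreducible representation of odd degree with rational character. It is nontrivial on $N$. After tensoring with its determinant, its image does not contain $-1$, and so has trivial center.
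\end{proof}

\subsection{Solvability}

\begin{thm}\label{thm:B}
Any two elements of $\supp V$ generate a solvable group.
\end{thm}

\begin{proof}
Suppose not, and choose a non-solvable $K=\langle x,y\rangle$ of minimal order. Take $\rho$ from Lemma \ref{lem:NT} and compute in $\rho(K)$. By Proposition \ref{prop:braid}, $\delta:=xyx=yxy$. Since $\delta^2=(xy)^3$ is central, it is trivial. So $\rho(K)$ is a quotient of $PSL_2(\ZZ)$, with $x,y$ the images of the standard unipotent generators. Also $y^2xy^2x=\delta^2=1$.

The element $y'=y^2xy^{-2}$ lies in $\supp V$, and in $\rho(K)$ it equals $x^{-1}y^{-4}$. So the image of $\langle x,y'\rangle$ is that of $\Gamma_0(4)$. This group contains $\Gamma(4)$, which is normal with quotient $S_4$. Hence $\langle x,y'\rangle$ is not solvable, and by minimality it equals $K$.

Apply Proposition \ref{prop:braid} to $(x,y')$ with the same $\rho$. It gives $(xy'x)^2=1$. Now $xy'x=y^{-4}x=y^{-5}\delta y^{-1}$ is conjugate to $\delta y^{-6}$, and $(\delta y^{-6})^2=x^{-6}y^{-6}$. So $x^6=y^{-6}$ is central, hence trivial. Thus $\rho(K)$ is a quotient of the Euclidean triangle group of type $(2,3,6)$. That group is solvable, a contradiction.
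\end{proof}

\begin{cor}\label{cor:B}
Let $x\in\supp V$. In any almost simple quotient of $G$, the image of $x$ is a $2$-element, or has order $3$ and is one of the following: a long root element of a group of Lie type over $\mathbb F_3$, a short root element of $G_2(3)$, or a pseudoreflection in $PGU_d(2)$. Moreover, $x^3$ is a $2$-element modulo the solvable radical of $G$.
\end{cor}

\begin{proof}
By Guest \cite[Corollary 1.5]{Gu}, every other element of an almost simple group generates a non-solvable group with one of its conjugates. This proves the first claim.

For the second, pass to the quotient by the radical and let $T$ be a component. If $x$ normalizes $T$, the same result shows that $x^3$ induces an automorphism of $2$-power order. If it does not, then $x^2$ centralizes $T$, since otherwise two conjugates of $x$ generate a non-solvable group \cite[Lemma 2.1]{Gu}. The quotient acts faithfully on the product of its components.
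\end{proof}

\section{Applications}

Now let $\cC=\GG$, and let $V$ be simple with support $X$ and $\dim\bB(V)<\infty$. All braid group representations of $\cC$ have finite image \cite{ERW}. The ribbon twist $\theta$ acts on vectors of degree $h$ by the action of $h$. On such vectors $\theta^{|h|}$ is a scalar $\vartheta(h)$, which depends only on $\Phi$ and $h$ and satisfies $\vartheta(h)^{|h|}=1$.

\subsection{A criterion in terms of Hurwitz orbits}

The group $\Gamma$ acts on the triples $(x,y,g)\in X\times X\times G$ modulo simultaneous conjugation. Here $s$ replaces $(x,y)$ by $(xyx^{-1},x)$, and $J$ conjugates $y$ and $g$ by $yg$. The genus $\gamma$ of an orbit $O$ is given by $2\gamma-2=\sum(w-1)-2|O|$, where $w$ runs over the lengths of the cycles of $s$, $J$ and $sJ$ on $O$. It is nonnegative by the Riemann--Hurwitz formula.

An orbit contributes to $M_t(\lambda,\mu)$ a direct summand $W=\bigoplus_{o\in O}W_o$, whose terms have a common dimension $r$. Suppose $(sJ)^2=1$ on $W$. A cycle of length $w$ of an operator $T$ contributes $r(w-1)/2+e(T^w|W_o)$ to $e(T)$. Therefore
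\begin{equation}\label{eq:orbit}
p(W)=r(\gamma-1)+\sum_{\text{cycles}}e(T^w|W_o)+\dim W^\Gamma ,
\end{equation}
and likewise for $W^*$.

\begin{cor}
Every orbit has genus at most $1$.
\end{cor}

\begin{proof}
Choose simple objects $\lambda,\mu$ with $r>0$. Then $(sJ)^2$ is the scalar $t^2\theta_\mu/(\theta_V^2\theta_\lambda)$, and we choose $t$ to make it $1$. If $\gamma\geq2$, then \eqref{eq:orbit} contradicts Theorem \ref{thm:A}(3).
\end{proof}

This test involves neither $\Phi$ nor the representation defining $V$. The second half of Theorem \ref{thm:A}(3) gives a sharper one.

Let $g\in G$ satisfy $C_G(g)=\langle g\rangle$, and put $N=\operatorname{lcm}(2,|g|)$. Let $O$ be an orbit of triples $(x,y,g)$ with trivial centralizer such that $xyg$ is conjugate to $g$. Call a cycle of $J$ on $O$ \emph{full} if its length is $|yg|$.

\begin{lemma}\label{lem:loop}
Suppose that $O$ contains distinct full cycles of lengths $w_1,\dots,w_k$, with scalars $\vartheta_i=\vartheta(yg)$. Put $e_i=N/\gcd(N,w_i)$. Then $\sum_i(1-1/e_i)\le2$.

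If equality holds, there are a coset $Z$ of the group of $N$-th roots of unity and a sign $\epsilon$ such that, for every $z\in Z$, the numbers $\beta_i(z)=e((z^{w_i}\vartheta_i)^\epsilon)$ lie in $\frac1{e_i}\ZZ$ and have sum $1$.
\end{lemma}

\begin{proof}
Let $\lambda$ run over the $|g|$ simple objects supported on the class of $g$, and let $t=\pm\theta_V$. Then $(sJ)^2=1$ on $M_t(\lambda,\lambda)$. As the triples have trivial centralizer, $O$ contributes a summand with $r=(\dim V_x)^2>0$.

We have $J=z\,(\id\otimes\theta_{V\otimes\lambda})$ with $z=\pm\theta_\lambda^{-1}$, and $z$ runs uniformly over a coset $Z$ of the $N$-th roots of unity. On the $i$-th full cycle, $J^{w_i}$ is the scalar $z^{w_i}\vartheta_i$.

By Theorem \ref{thm:A}(3), either $p$ vanishes on all these summands or it vanishes on all their duals. So \eqref{eq:orbit} gives $\sum_i\beta_i(z)\le1$ for all $z$, with a fixed sign $\epsilon$. The mean of $\beta_i$ over $Z$ is at least $\frac12(1-1/e_i)$, with equality only if $\beta_i$ takes values in $\frac1{e_i}\ZZ$. Averaging over $Z$ proves both claims.
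\end{proof}

\subsection{Classes of involutions}

Let $Q_n$ be the root lattice of type $A_{n-1}$, and put $G(a,a,n)=(Q_n/aQ_n)\rtimes S_n$. Its reflections are the elements $(ij;u)$, $u\in\ZZ/a$, lying over the transpositions.

\begin{prop}\label{prop:list}
Let $H$ be a dihedral group of order $2n$ with $n\ge5$ odd, or one of $S_6$, $G(4,4,3)$, $G(2,2,5)$, $G(3,3,5)$. For every $3$-cocycle on $H$, every simple object supported on the reflections of $H$ has an infinite-dimensional Nichols algebra.
\end{prop}

\begin{proof}
We assume the contrary and apply Lemma \ref{lem:loop}.

\emph{Dihedral groups.} Let $g$ be a reflection, so that $N=2$. Write $x,y,g$ as the reflections of $\ZZ/n$ with centers $a_1,a_2,a_3$. Up to conjugation the triple is the vector $\pm(u,v)=\pm(a_1-a_2,a_2-a_3)$, and
\[
s(u,v)=(u,u+v),\qquad J(u,v)=(u-2v,v).
\]
These maps generate $SL_2(\ZZ/n)$, so the primitive vectors form one orbit. It contains $\varphi(n)/2$ full cycles of length $1$, where $v=0$, and $\varphi(n)/2$ full cycles of length $n$, where $v$ is a unit. All have $e_i=2$. So $\varphi(n)\le4$, which forces $n=5$ and equality in the lemma. The cycles of length $1$ give $Z=\{\pm1\}$. Those of length $5$ then give $\vartheta_i=1$. For $z=1$ all $\beta_i$ vanish, a contradiction.

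\emph{The group $S_6$.} Let $g$ be a $6$-cycle, so that $N=6$. The element $xyg$ is a $6$-cycle exactly when $x$ joins the two cycles of $yg$. Start with $y$ such that $yg$ has a fixed point $i$. The triple generates $S_6$, and its $J$-cycle contains every $x=(ij)$. Applying $s$, we see that the orbit contains triples in which $yg$ has each of the types $(1,5)$, $(2,4)$, $(3,3)$.

In the first two cases $C(y)\cap C(g)=1$. So the length of the $J$-cycle is that of the orbit of $x$ under $\langle yg\rangle$, namely $5$ or $4$. In the third case this orbit has length $3$ and $C(y)\cap C(g)$ has order $2$, so the length is $3$. The three cycles are full, with $(e_i)=(6,3,2)$, and equality holds in the lemma. Choose $z$ with $\beta_1(z)=0$. Then $\beta_2+\beta_3=1$ with $\beta_2\in\{0,\frac13,\frac23\}$ and $\beta_3\in\{0,\frac12\}$, which is impossible.

\emph{The groups $G(a,a,n)$.} Here $n$ is an odd prime not dividing $a$. Let $g\in S_n$ be an $n$-cycle. It has no nonzero fixed point on $Q_n/aQ_n$. So $C_H(g)=\langle g\rangle$, this group acts freely on the reflections, and all elements over $n$-cycles are conjugate to $g$.

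For $y=(ij;u)$, the element $yg$ has two cycles of coprime lengths $n_1,n_2$, with cycle sums $\pm u$. Its order is $n_1n_2|u|$, which is prime to $n$. If $x$ joins the two cycles, then $(yg)^{n_1n_2}$ shifts the parameter of $x$ by $\pm nu$. So every $J$-cycle is full, and has $e_i\ge n$.

Take $x=(ij;1)$ and $y=(ij;0)$, with $n_1=1$. Along the $s$-cycle of this triple, $y$ takes all $a$ values $(ij;u)$. The corresponding elements $yg$ are pairwise non-conjugate, so we obtain $a$ distinct $J$-cycles. For $n=5$, applying a power of $J$ and then $s$, as for $S_6$, gives a further cycle with $\{n_1,n_2\}=\{2,3\}$. Thus $\sum(1-1/e_i)$ is at least $4\cdot\frac23$ for $n=3$, and at least $3\cdot\frac45$ for $n=5$. Both exceed $2$.
\end{proof}

We also need the following consequence of Li's classification \cite[Theorem A]{Li}.

\begin{lemma}\label{lem:Li}
Let $H\le G$ be generated by two distinct $H$-conjugacy classes contained in $X$ that do not commute with each other. Then both have at most $4$ elements, and one has at most $2$.
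\end{lemma}

\begin{proof}
Choose simple summands of the restriction of $V$ supported on the two classes. By \cite{Li}, the union of their supports is one of the quandles $Z_T^{4,1}$, $Z_2^{2,2}$, $Z_3^{3,1}$, $Z_3^{3,2}$, $Z_4^{4,2}$. The superscripts are the sizes of the two classes.
\end{proof}

\begin{thm}\label{thm:C}
Suppose that $X$ consists of involutions and generates the non-solvable group $G$. Then $G\cong S_5$ and $X$ is the class of transpositions.
\end{thm}

\begin{proof}
\textbf{Step 1. We have $|xy|\le4$ for all $x,y\in X$.} Odd orders at least $5$ are excluded by Proposition \ref{prop:list}, and even orders at least $6$ by Lemma \ref{lem:Li}.

\textbf{Step 2. There are no $a,b,c\in X$ with $|ab|=4$, $|ac|=3$, $|bc|=2$.} They would generate the Weyl group of type $B_3$ or its quotient by the center. There $a$ has six conjugates and is not conjugate to $b$, contrary to Lemma \ref{lem:Li}.

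\textbf{Step 3. We have $|xy|\le3$ for all $x,y\in X$.} Suppose $|xy|=4$, and put $x'=yxy$ and $y'=xyx$. Since $G$ is not a $2$-group, the Baer--Suzuki theorem gives $z\in X$ with $|xz|=3$. Step 2 shows that $|yz|,|y'z|\in\{3,4\}$. Applied to $z,y,y'$, it shows that these two orders are equal.

If both are $3$, then $y,z,zxz$ satisfy the Coxeter relations of type $\widetilde A_2$, and the root translation $yx$ has order $4$. So they generate a quotient of $G(4,4,3)$. Every nontrivial normal subgroup of that group contains $(yx)^2$, so the quotient is $G(4,4,3)$ itself. This contradicts Proposition \ref{prop:list}.

If both are $4$, put $z'=yzy$. Then $x$ commutes with $x'$, and $z$ with $z'$. Step 2, applied to $z,x',x$, gives $|x'z|=|xz'|\in\{2,3\}$. So $\langle x,z,x',z'\rangle$ is a quotient of the Coxeter group of type $A_2\times A_2$ or $\widetilde A_3$, and it is normalized by $y$. The class of $x$ in $H=\langle x,y,z\rangle$ is the image of the set of reflections, and has at least six elements. In either Coxeter group, every reflection has a product of order at most $3$ with $x$ or with $z$. So $y$ is not in this class, contrary to Lemma \ref{lem:Li}.

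\textbf{Step 4.} Now $X$ is a class of $3$-transpositions. Let $\overline G$ be the quotient of $G$ by its solvable radical. If two elements of $X$ have distinct images in $\overline G$, their product has the same order in $G$ and in $\overline G$.

By Fischer's classification \cite{Fis,CH}, $\overline G$ with its class is one of the following: a symmetric group; a symplectic or orthogonal group over $\mathbb F_2$; a unitary group over $\mathbb F_4$; an orthogonal group over $\mathbb F_3$; a Fischer group; or one of two triality extensions. Except for $S_5$, each contains a subgroup $S_6$ whose transpositions lie in the class. Lifts of its Coxeter generators would generate $S_6$ in $G$, contrary to Proposition \ref{prop:list}. So $\overline G=S_5$.

Lifts of $(12),(23),(34),(45)$ to $X$ generate a subgroup $S\cong S_5$. If $X\not\subset S$, then some lift of $(15)$ lies outside $S$. The five lifts satisfy the Coxeter relations of type $\widetilde A_4$, and a root translation has order $a\in\{2,3\}$. The $S_5$-module $Q_5/aQ_5$ is simple, so they generate $G(a,a,5)$. This again contradicts Proposition \ref{prop:list}. Hence $G=S$.
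\end{proof}

\subsection{Coquasi-Hopf algebras over symmetric groups}

\begin{cor}
Let $n\ge6$. Every finite-dimensional pointed coquasi-Hopf algebra whose group of group-like elements is $S_n$ is of the form $(\CC S_n,\Phi)$.
\end{cor}

\begin{proof}
Otherwise its associated graded coquasi-Hopf algebra is the bosonization of a nontrivial coradically graded Hopf algebra in ${}^{S_n}_{S_n}\mathcal{YD}^\Phi$ \cite[\S2.3]{LL}. This contains $\bB(V)$ for some simple $V$. Let $x\in\supp V$.

If $x=1$, the braiding is the flip and $\bB(V)$ is a polynomial algebra. If $x$ is an involution, its conjugates form a single class of the group $A_n$ or $S_n$ that they generate, and Theorem \ref{thm:C} applies.

If $|x|>2$, then on some invariant subset $x$ is a cycle of length at least $5$, or has one of the types
\[
(3,1,1),\quad(3,2),\quad(3,3),\quad(4,1),\quad(4,2),\quad(4,3),\quad(4,4).
\]
In each case two permutations of that type generate a non-solvable group. For $(3,3)$ and $(4,4)$, use $PSL_2(5)$ and $PSL_2(7)$ on the projective line. In the other cases one obtains a group containing $A_5$. This contradicts Theorem \ref{thm:B}.
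\end{proof}

\end{document}
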